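\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Every heavy top is chaotic, except those of\\ Euler, Lagrange and Kovalevskaya}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Euler--Poisson equations
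\[
\dot M=M\times I^{-1}M+\gamma\times r,\qquad \dot\gamma=\gamma\times I^{-1}M,
\]
of a heavy rigid body with a fixed point. We prove that, unless the body is one of the integrable tops of Euler, Lagrange and Kovalevskaya, the flow has positive topological entropy on some level of the classical integrals. At zero area constant the only further exception is the Goryachev--Chaplygin top. No parameter of the body is assumed to be small or generic.

The main case is that of two equal moments of inertia, where we find chaos at energies close to that of the upright equilibrium. The proof uses a shooting argument for homoclinic orbits, a finitely smooth normal form at the equilibrium, and one explicit monodromy computation.
\end{abstract}

\section{Introduction}

In the equations of the abstract, $M\in\R^3$ is the angular momentum, $\gamma$ is the upward unit vector, and $r$ is the position of the center of mass multiplied by the weight. All three are written in a frame attached to the body. The eigenvalues $I_1,I_2,I_3$ of the inertia tensor $I$ are positive and, as for any real body, each is at most the sum of the other two. The flow preserves the compact sets
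\[
\cS_{c,h}=\Bigl\{|\gamma|=1,\quad \langle M,\gamma\rangle=c,\quad
\tfrac12\langle M,I^{-1}M\rangle+\langle r,\gamma\rangle=h\Bigr\}.
\]
The number $c$ is the \emph{area constant}. Up to the numbering of the axes, an additional integral is known in four cases:
\begin{itemize}
\item Euler: $r=0$;
\item Lagrange: $I_1=I_2$, $r_1=r_2=0$ (this includes $I_1=I_2=I_3$);
\item Kovalevskaya: $I_1=I_2=2I_3$, $r_3=0$;
\item Goryachev--Chaplygin: $I_1=I_2=4I_3$, $r_3=0$, and only for $c=0$.
\end{itemize}

\medskip
\noindent\textbf{Question.} \emph{Is every other heavy top chaotic, in the sense that the flow on some $\cS_{c,h}$ has positive topological entropy?}
\medskip

We show that the answer is yes.

\subsection{Nonintegrability and chaos: earlier results}

The absence of further integrals is well understood. Ziglin proved that the list above is complete for meromorphic integrals \cite{Z2} and for real analytic ones \cite{Z3}. Maciejewski and Przybylska \cite{MP} gave a proof by differential Galois theory. These arguments take place in complex time and do not produce chaotic real motions.

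Such motions have been obtained by perturbation theory. If the three moments are distinct, then at high energy the system is close to Euler's top, whose separatrices split. This is due to Kozlov, Ziglin and Dovbysh; see \cite{Ko,Z1,Do}. Holmes and Marsden \cite{HM} treated bodies close to Lagrange's top. Kozlov and Treshchev \cite{KT} used splitting of separatrices for $I_1=I_2$ and small $I_3/I_1$.

When two moments are equal, the free body has no separatrices, so high energy is of no help. To our knowledge the Question has remained open for such bodies outside of perturbative ranges of the parameters. This is the family that contains the tops of Kovalevskaya and Goryachev--Chaplygin, and a proof has to single these out.

\subsection{Zero area constant and the mechanical system on the sphere}\label{sec:setup}

Suppose that two moments are equal and that the top is not that of Euler or Lagrange. After a choice of units and of a frame,
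\[
I^{-1}M=M+b\,m\,n,\quad m=\langle n,M\rangle,\quad r=(0,0,1),\quad
n=(n_1,0,n_3)=(\sin\chi,0,\cos\chi),
\]
where $0<\chi\le\pi/2$, $b\ge-1/2$ and $b\neq0$. The Kovalevskaya top is $n_3=0$, $b=1$. The Goryachev--Chaplygin top is $n_3=0$, $b=3$. Put $\gamma=(x,y,z)$, $f=(-n_3,0,n_1)$ and $M_f=\langle M,f\rangle$. The equations of motion give
\begin{equation}\label{eq:cart}
\begin{gathered}
\dot m=n_1y,\qquad \dot M_y=-x+bmM_f,\qquad \dot M_z=-bn_1mM_y,\\
\dot x=yM_z-zM_y+bn_3my,\qquad \dot y=zM_x-xM_z+bm(n_1z-n_3x).
\end{gathered}
\end{equation}
For $c=0$ this is a mechanical system on the sphere. In the coordinates
$\gamma=\cos\theta\;n+\sin\theta\,(\cos\varphi\;f+\sin\varphi\;e_y)$ we have $p_\varphi=m$, and the Hamiltonian is
\begin{equation}\label{eq:ham}
H=\frac{p_\theta^2}2+\Bigl(b+\frac1{\sin^2\theta}\Bigr)\frac{m^2}2
+n_3\cos\theta+n_1\sin\theta\cos\varphi-1 .
\end{equation}
We write $E=h-1$ for its value. The upright equilibrium $O=\{\gamma=r,\ M=0\}$ has energy $E=0$. It is a saddle, with exponent $1$ in the $x$-direction and exponent
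\[
\lambda=\sqrt{1+bn_1^2}\neq1
\]
in the $y$-direction. The \emph{meridian} $\gamma=(\sin\psi,0,\cos\psi)$ carries the pendulum motions $\ddot\psi=\sin\psi$, with $M=(0,-\dot\psi,0)$. If $n_3=0$, the \emph{equator} $x=0$ carries a second pendulum.

\subsection{Homoclinic loops and the passage across the critical energy}

Our starting point is the paper of Kaloshin and Zhang \cite{KZ} on the slow mechanical system at a double resonance. They study a saddle with distinct real exponents by composing local maps near the saddle with global maps along homoclinic loops. Two of their conclusions guide us. First, a loop and its time reversal are shadowed by two periodic orbits for $E>0$ and by a single one for $E<0$, which joins the two directions of motion. Second, two loops that leave and enter the saddle in the same weak direction produce a horseshoe. Results of this type go back to Turaev and Shilnikov \cite{TS}; variational versions are in \cite{BN,BR}.

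In \cite{KZ} the loops are assumed to be transverse and to avoid the strong directions. These conditions are generic, but a given top cannot be perturbed, and both fail for some tops. We proceed as follows.

Since $\dot m=n_1y$, every orbit that leaves $O$ into the hemisphere $y>0$ comes back to the meridian. Shooting then gives a symmetric homoclinic orbit $\delta$. For $b>0$ and $n_3>0$ we show by a trapping argument that $\delta$ avoids the strong direction. Then $\delta$ and its mirror image are two loops in the same weak direction. The same happens for $b>3$ and $n_3=0$.

In the remaining cases one of the pendulum loops follows the strong direction. We show that the unstable manifolds of the nearby periodic orbits are bent at the saddle, by an amount proportional to a reflection coefficient of the variational equation. This forces a crossing with the stable manifolds near $\delta$. For the equatorial loop with $0<b<3$, the coefficient vanishes exactly at the Kovalevskaya top. Reflection coefficients play a similar role at saddle-centers \cite{Le,GR}. Loops in an invariant plane of a real saddle are studied in \cite{BLT}.

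\subsection{Statement of the results}

\begin{thm}\label{thm:main}
Suppose that the top is not that of Euler, Lagrange, Kovalevskaya or Goryachev--Chaplygin. Then the flow on $\cS_{0,h}$ has positive topological entropy for all $h$ in an open interval. If two moments of inertia are equal, the critical energy $|r|$ can be taken as an endpoint of this interval.
\end{thm}

\begin{thm}\label{thm:GC}
For the Goryachev--Chaplygin top with $r\ne0$, let $h>|r|$ be close enough to $|r|$. Then the flow on $\cS_{c,h}$ has positive topological entropy for all sufficiently small $c\ne0$.
\end{thm}

\begin{cor}
Every heavy top other than those of Euler, Lagrange and Kovalevskaya has positive topological entropy on some $\cS_{c,h}$.
\end{cor}

\begin{rmk}
The exceptions are necessary, since analytic integrability forces zero entropy on regular levels; see \cite{Pa,LLZ}. In all other cases Katok's theorem \cite{Ka} gives a hyperbolic horseshoe, which persists for nearby values of $c$ and $h$.
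\end{rmk}

Theorem~\ref{thm:main} rests on two general criteria. We say that two regular analytic arcs on a surface \emph{cross} at an isolated common point if one passes there from one side of the other to the opposite side. Equivalently, their contact has odd order. Two invariant surfaces in an energy level cross along an orbit if their traces on a section cross. Consider the following assumptions.

\begin{enumerate}
\item[A1.] $H$ is a real analytic mechanical Hamiltonian on the sphere, and $O$ is the equilibrium at a nondegenerate maximum of the potential. We have $H(O)=0$, and the exponents satisfy $0<\lambda_1<\lambda_2$. The directions of $\lambda_1$ and $\lambda_2$ are called \emph{weak} and \emph{strong}.
\item[A2.] $W^u(O)$ and $W^s(O)$ cross along two distinct homoclinic orbits. These leave $O$ tangent to the same weak unstable ray, and enter $O$ tangent to the same weak stable ray.
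\end{enumerate}

\begin{thm}\label{thm:weak}
Under {\rm A1} and {\rm A2}, the flow on $\{H=E\}$ has positive topological entropy for all small $E$ of one sign.
\end{thm}

For the second criterion, suppose that $H$ is invariant under a reflection $S$ of the sphere. Suppose that $O$ lies on the fixed circle and is the unique maximum point of the potential on it. Let $\psi\in\R/2\pi\Z$ be the angle on the circle, with $\psi=0$ at $O$, and let $y$ be a normal coordinate, odd under $S$.

The invariant cylinder $\cC=\{y=\dot y=0\}$ contains two loops $\sigma^\pm$, along which $\pm\dot\psi>0$. For small $E>0$ it contains two rotations $P_E^\pm$. For small $E<0$ it contains one oscillation, which we denote by both $P_E^+$ and $P_E^-$. Let $R$ be the composition of $S$ with time reversal, so that $R(P^\pm_E)=P^\mp_E$. On each energy level, $R$ preserves the section
\[
\Pi=\{y=0,\ \dot y\ne0\}
\]
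and acts on it as the reflection in the curve $\Fix R=\{\dot\psi=0\}$.

Put $\nu=\lambda_2/\lambda_1$ and assume:
\begin{enumerate}
\item[B1.] The fixed circle is tangent to the strong direction, and $\nu<2$.
\end{enumerate}
The variational equation for $y$ along $\sigma^\pm$ is a second order equation in $\psi\in(0,2\pi)$, the same for both loops. Its endpoints are regular singular points with exponents $\pm1/\nu$, whose difference is not an integer. Let $D_0\sim\psi^{1/\nu}$ and $G_0\sim\psi^{-1/\nu}$ be the Frobenius solutions at $0$. Let $D_1\sim(2\pi-\psi)^{1/\nu}$ and $G_1\sim(2\pi-\psi)^{-1/\nu}$ be those at $2\pi$. Then
\begin{equation}\label{eq:conn}
D_0=\alpha G_1+\beta_+D_1,\qquad D_1=\alpha G_0+\beta_-D_0 .
\end{equation}
The same $\alpha$ occurs twice, as one sees by evaluating the constant symplectic product of $D_0$ and $D_1$ at both ends. The same computation shows that $D_0D_1'-D_0'D_1$ has the sign of $-\alpha$.

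\begin{enumerate}
\item[B2.] $\alpha\ne0$ and $\max(\alpha\beta_+,\alpha\beta_-)\ne0$.
\item[B3.] An arc $\Lambda\subset W^u(O)\cap\Pi$ passes from one side of $\Fix R$ to the other at some point, and crosses $R(\Lambda)$ there. If this crossing is not transverse, then $\nu<3/2$.
\end{enumerate}

\begin{thm}\label{thm:strong}
Under {\rm A1} and {\rm B1--B3}, the flow on $\{H=E\}$ has positive topological entropy for all small $E$ of one sign.
\end{thm}

Theorems \ref{thm:weak} and \ref{thm:strong} are proved in Sections \ref{sec:weak} and \ref{sec:strong}. Their assumptions are checked for the top in Sections \ref{sec:shoot}--\ref{sec:proof}. Appendix~\ref{app:euler} treats three distinct moments, and Appendix~\ref{app:GC} proves Theorem~\ref{thm:GC}.

\section{Crossings and the proof of Theorem \ref{thm:weak}}\label{sec:weak}

\subsection{Three tools}

We use the criterion of Burns and Weiss \cite{BW}, applied to Poincar\'e maps: \emph{if $P$ and $P'$ are hyperbolic periodic orbits of a three-dimensional flow, possibly equal, $W^u(P)$ crosses $W^s(P')$, and $W^u(P')$ crosses $W^s(P)$, then the topological entropy is positive.}

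The next lemma is a standard form of a topological horseshoe; compare \cite{KY}.

\begin{lem}\label{lem:paths}
Let $Q$ be a compact subset of a section, with a nonempty class of paths in $Q$, called traversing. Let $Q_1,Q_2\subset Q$ be disjoint compact sets. Let $\Phi:Q_1\cup Q_2\to Q$ be given by following the flow for a continuous positive time. Suppose that every traversing path has, for $j=1,2$, a subpath in $Q_j$ whose image is traversing. Then the flow has positive topological entropy.
\end{lem}

\begin{proof}
By induction, every finite word in $\{1,2\}$ is the itinerary of a point. By compactness, $\Phi$ has a compact invariant set that factors onto the one-sided full shift. The return times are bounded.
\end{proof}

The use of reversibility to produce crossings is also classical; see \cite{De}.

\begin{lem}\label{lem:rev}
Let $C\subset\Pi$ be a compact regular analytic arc whose endpoints do not lie on $R(C)$. Then $C$ crosses $R(C)$ at every point where it passes from one side of $\Fix R$ to the other.
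\end{lem}

\begin{proof}
If $C$ and $R(C)$ had a common subarc, they would agree by analytic continuation until one of them ends. After applying $R$ if necessary, an endpoint of $C$ would lie on $R(C)$. So the intersections are isolated.

Use the coordinates $(\psi,p)$, $p=\dot\psi$, in which $R(\psi,p)=(\psi,-p)$. If $C$ is transverse to $\Fix R$, it is locally a graph $\psi=g(p)$, and the odd function $g(p)-g(-p)$ changes sign. Otherwise $C$ and $R(C)$ are locally the graphs $p=\pm g(\psi)$, and $g$ changes sign.
\end{proof}

\subsection{Two loops in the same weak direction}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Choose coordinates $u=(u_1,u_2)$, $s=(s_1,s_2)$ that diagonalize the linear part at $O$ and in which $W^s_{loc}=\{u=0\}$ and $W^u_{loc}=\{s=0\}$. Then
\begin{gather*}
\dot u=\bigl(\operatorname{diag}(\lambda_1,\lambda_2)+O(|u|+|s|)\bigr)u,\\
H=h_1u_1s_1+h_2u_2s_2+O\bigl(|u||s|(|u|+|s|)\bigr),\qquad h_1h_2\ne0,
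\end{gather*}
with a similar equation for $s$. We may assume that the loops leave with $u_1>0$ and enter with $s_1>0$.

Fix a small $d>0$. In the box $\{|u|,|s|\le d\}$ the norm $|u|$ increases, $|s|$ decreases, and the two cones $\{\pm u_2\ge|u_1|\}$ are strictly forward invariant. The loops leave the box at interior points of the arc
\[
J=\{s=0,\ |u|=d,\ u_1\ge|u_2|\}.
\]
Near the points where they enter it we have $|s_2|\ll s_1$, and therefore
\begin{equation}\label{eq:entry}
\Bigl|\frac{H}{h_1d}-u_1\Bigr|\le\frac{|u|}{10}.
\end{equation}

Choose short disjoint arcs $J_1,J_2\subset J$ around the two exit points. By the crossing assumption and \eqref{eq:entry}, the global map along the $j$-th loop takes the endpoints of $J_j$ into the interiors of opposite cones. Fix $\eta>0$ so small that the global maps are defined on $J_j\times\{|s|\le\eta\}$ and have the same property there.

Let $E$ be small, with the sign of $h_1$, and put
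\[
Q=\{|u|=d,\ u_1\ge|u_2|,\ |s|\le\eta,\ H=E\}.
\]
Call a path in $Q$ traversing if it joins the sides $u_2=\pm u_1$. Such paths exist, and each contains a subpath running over $J_j$. The image of this subpath under the global map joins the two cones. It avoids $u=0$ because $E\ne0$. Hence the flow through the box carries it to a path on $\{|u|=d\}$ that again joins the two cones.

Consider a point of the last path with $|u_1|\ge|u_2|$. Its orbit satisfied this inequality during the whole passage, so $u_1$ kept its sign. By \eqref{eq:entry}, at the entrance $u_1>0$ and $|u|=O(|E|)$. Thus the passage is long, and $|s|\le\eta$ at the exit if $E$ is small. So the last path contains a traversing one. Lemma~\ref{lem:paths} applies, with $Q_j$ the set of points of $Q$ over $J_j$ that return to $Q$ in this way.
\end{proof}

\section{Orbits arriving along the strong direction and the proof of Theorem \ref{thm:strong}}\label{sec:strong}

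\subsection{The normal form and the local map}

Rescale time so that $\lambda_1=1$ and $\lambda_2=\nu$. We use the equivariant version of the finitely smooth normal form theorem \cite{Bo}; see also \cite{BK}. It states that a smooth vector field that commutes with an involution is, near a hyperbolic zero and for every finite $l$, equivariantly $C^l$-conjugate to a polynomial field whose nonlinear terms are resonant.

We obtain $C^4$ coordinates $(u_1,s_1,u_2,s_2)$ in which $S$ changes the signs of the weak variables $u_1,s_1$, and the field is $L+N$. Here $L=\operatorname{diag}(1,-1,\nu,-\nu)$, and $N$ is a polynomial field without linear terms that commutes with $L$ and $S$. We normalize so that $y=u_1+s_1$ and $\psi=u_2+s_2$ to first order. The quadratic part of $H$ is then $-h_1u_1s_1-h_2u_2s_2$ with $h_1,h_2>0$.

Since $2\notin\nu\Z$, the monomials of $N$ have the following form.
\begin{itemize}
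\item In the $u_1$- and $s_1$-components they are odd in the weak variables. Those that are linear in the weak variables are divisible by $u_2s_2$.
\item In the $u_2$-component they are even in the weak variables. Those of degree less than four in these variables are divisible by $u_2\cdot u_2s_2$ or by $u_2\cdot u_1s_1$. The same holds in the $s_2$-component, with the first factor replaced by $s_2$.
\end{itemize}
Every resonant monomial in an $s$-component contains $s_1$ or $s_2$, so $W^u_{loc}(O)=\{s_1=s_2=0\}$.

For a small $d>0$ define the sections
\[
\Out^\pm=\{u_2=\pm d\},\qquad \In^\pm=\{s_2=\mp d\},\qquad \Sigma=\{u_1=d\}.
\]
The loop $\sigma^\pm$ runs from $\Out^\pm$ to $\In^\pm$.

\begin{lem}\label{lem:local}
Fix $C>0$. Consider a point of $\In^\pm$ near $\sigma^\pm$ with energy $E$, with $\eps=|u_1|>0$, and with $|s_1|\le C\eps$. Until $|u_1(t)|$ or $|u_2(t)|$ reaches $d$, its orbit satisfies
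\begin{gather*}
u_1(t)=e^t\bigl(u_1+o(\eps)\bigr),\qquad s_1(t)=e^{-t}\bigl(s_1+o(\eps)\bigr),\qquad
s_2(t)=\mp de^{-\nu t}(1+o(1)),\\
u_2(t)=\pm k_\pm e^{\nu t}\bigl(E+h_1u_1s_1+o(|E|+\eps^2)\bigr),
\end{gather*}
uniformly as $(E,\eps)\to0$. Here $k_\pm$ are positive constants.
\end{lem}

\begin{proof}
We first prove the formula for $u_2(0)$. The function $H$ is even in the weak variables and vanishes on the $s_2$-axis. Let $q(u_1,s_1;s_2)$ be its quadratic part in the weak variables on $\{u_2=0\}$. An orbit that starts on $\{u_2=0\}$ with weak variables of size $\eps$ keeps $u_2=O(\eps^4)$ for bounded times. Hence $q$ is an integral of $L$.

The coefficients of $u_1^2$, $u_1s_1$ and $s_1^2$ in $q$ are therefore multiples of $|s_2|^{2/\nu}$, $1$ and $|s_2|^{-2/\nu}$ on each half-axis. They are $C^2$ functions of $s_2$, and $1<2/\nu<2$. So $q=-h_1u_1s_1$. Solving $H=E$ for $u_2$ on $\In^\pm$ gives the formula at $t=0$.

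Now write the orbit as $e^{tL}(U_1,S_1,U_2,S_2)$. The new variables follow the field $N$. Put $\mu=\max(\eps,|E|^{1/\nu})$. As long as $U_1,S_1=O(\eps)$, $U_2=O(\mu^\nu)$ and $|S_2|\le2d$, the list of monomials gives
\[
\dot U_1,\ \dot S_1=O(\eps\mu^\nu),\qquad \dot U_2=O(\mu^{2\nu}),\qquad \dot S_2=O(\mu^\nu).
\]
These bounds persist for $t\le2|\log\mu|$. They imply the stated formulas, since $\mu^{2\nu}|\log\mu|=o(|E|+\eps^2)$.

Finally, the orbit exits before the time $2|\log\mu|$. If $\mu=\eps$, this follows from the formula for $u_1$. Otherwise $\eps^2=o(|E|)$, and it follows from the formula for $u_2$.
\end{proof}

\subsection{Unstable manifolds of the periodic orbits}

Along the $s_2$-axis the variational equation has the solutions $e^t\partial_{u_1}$ and $e^{-t}\partial_{s_1}$. The $y$-component of the first is $|\psi|^{-1/\nu}$ times a $C^3$ function of $\psi$, where $\psi$ is measured from $O$. It therefore contains no term $|\psi|^{1/\nu}$, and is a positive multiple of the Frobenius solution $G$. The $y$-component of the second is a positive multiple of $D$.

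By \eqref{eq:conn}, the differential of the global map $\Out^\pm\to\In^\pm$ at $\sigma^\pm$ takes the $u_1$-axis to a line $s_1=\kappa_\pm u_1$, where $\kappa_\pm$ has the sign of $\alpha\beta_\pm$. For $\eta>0$ put
\[
K^\pm=\{|s_1-\kappa_\pm u_1|\le\eta|u_1|\}\subset\In^\pm .
\]

\begin{lem}\label{lem:unst}
For every $\eta>0$ there is $\eps_0>0$ with the following property. For all small $E\ne0$ the orbit $P_E^\pm$ is hyperbolic, and $W^u(P_E^\pm)\cap K^\pm$ contains an arc joining $u_1=0$ to $u_1=\eps_0$.
\end{lem}

\begin{proof}
Take a point of $K^+$ or $K^-$ with $0<\eps\le\eps_1|E|^{1/\nu}$, where $\eps_1$ is a small constant. By Lemma~\ref{lem:local} its orbit reaches $\Out^+$ or $\Out^-$, following the periodic orbit. There $|u_1|\asymp\eps|E|^{-1/\nu}$, and $s_1/u_1\to0$ as $E\to0$.

The global maps are smooth and preserve $\cC$. So if $\eps_1$ and $E$ are small, the orbit returns to $K^+\cup K^-$, even with $\eta$ replaced by $\eta/2$. At the return $|u_1|\ge c\,\eps|E|^{-1/\nu}$, where $c>0$ does not depend on $E$.

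Letting $\eps\to0$, we see that the linearized return map has an expanding eigenvector inside the cone. Since the map preserves area, the periodic orbit is hyperbolic, and a short arc of its unstable manifold lies in the cone. Iterate this arc, each time cutting it off at the first point where $\eps=\eps_1|E|^{1/\nu}$. Eventually the images reach $|u_1|=c\,\eps_1=:\eps_0$. Apply $S$ if $u_1<0$ on them.
\end{proof}

\subsection{Crossing of the invariant manifolds}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Let $\delta$ be the homoclinic orbit through the crossing point in B3. It is not in $\cC$, so it leaves $O$ in the weak direction. After applying $S$ we may assume that it meets $\Sigma$, and that $|u_2|<d$ at that point.

On each energy level use $(\xi,\zeta)=(u_2,s_2)$ as coordinates on $\Sigma$. Identify a neighborhood of $\delta$ in $\Sigma$ with one in $\Pi$ by the flow. For $E=0$ we then have $\Lambda\subset\{\zeta=0\}$ and $\delta=(\xi_\delta,0)$. Shorten $\Lambda$ so that it meets $R(\Lambda)$ only at $\delta$.

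Follow the arcs of Lemma~\ref{lem:unst} to $\Sigma$. By Lemma~\ref{lem:local}, a point with $u_1=\eps$ arrives at
\begin{equation}\label{eq:exit}
\xi=\pm c_\pm\,\eps^{-\nu}\Bigl[(1+o(1))E+\bigl(h_1\kappa_\pm+O(\eta)\bigr)\eps^2\Bigr],
\qquad \zeta=\mp c_0\,\eps^\nu(1+o(1)),
\end{equation}
provided that this value of $|\xi|$ stays below $d$. The constants $c_\pm,c_0$ are positive. We have decreased $\eps_0$ so as to absorb a term $o(1)$ into $O(\eta)$.

Recall that $R(W^u(P_E^\pm))=W^s(P_E^\mp)$. By the Burns--Weiss criterion it suffices to find a crossing of one of the two arcs with its $R$-image for $E<0$, or of both arcs with their $R$-images for $E>0$.

\medskip
\emph{Case 1: $\xi_\delta\ne0$.} Take $E<0$, and choose the sign so that $\pm E\xi_\delta>0$. Restrict $\eps|E|^{-1/\nu}$ to a suitable fixed interval. By \eqref{eq:exit}, the corresponding subarc converges as $E\to0$, together with its endpoints, to a short segment of $\Lambda$ around $\delta$. Lemma~\ref{lem:rev} gives the crossing.

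\medskip
From now on $\xi_\delta=0$. Let $C_E^\pm$ be a subarc on which $\eps$ runs from $A|E|^{1/\nu}$ to $\eps_0$, where $A$ is large and $\eps_0$ is small. Let $E\to0$ with a fixed sign. By \eqref{eq:exit}, all limit points of $C^\pm_E$ lie in $X=Y^\pm\cup\{\delta\}\cup Z^\pm$. Here $Y^\pm$ is the half of $\Lambda$ on which $\pm E\xi>0$, and $Z^\pm$ consists of points
\begin{equation}\label{eq:Z}
\xi=\pm c_\pm\bigl(h_1\kappa_\pm+O(\eta)\bigr)\eps^{2-\nu},\qquad
\zeta=\mp c_0\,\eps^\nu(1+o(1)),\qquad 0<\eps\le\eps_0 .
\end{equation}
One endpoint of $C_E^\pm$ accumulates in $Y^\pm$ and the other in $Z^\pm$. Suppose that
\begin{equation}\label{eq:good}
Y^\pm \text{ and } Z^\pm \text{ lie strictly on opposite sides of }\Fix R,
\qquad Z^\pm\cap R(\Lambda)=\emptyset .
\end{equation}
Then $X\cap R(X)=\{\delta\}$. So for small $E$ the endpoints of $C_E^\pm$ lie on opposite sides of $\Fix R$ and not on $R(C_E^\pm)$, and Lemma~\ref{lem:rev} gives a crossing. It remains to arrange \eqref{eq:good}.

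\medskip
\emph{Case 2: $\Lambda$ is transverse to $\Fix R$.} Suppose that $\kappa_\pm\ne0$. Take $\eta\ll|\kappa_\pm|$, and give $E$ the sign of $-\kappa_\pm$. On $Z^\pm$ we have $|\zeta|\asymp|\xi|^{\nu/(2-\nu)}$, with exponent greater than $1$. Moreover, $\xi$ has opposite signs on $Y^\pm$ and $Z^\pm$. This gives the first half of \eqref{eq:good}.

If $R(\Lambda)$ is transverse to $\Lambda$, the second half is clear. Otherwise the contact has odd order at least $3$, so $\zeta=O(|\xi|^3)$ on $R(\Lambda)$. By B3 we have $\nu/(2-\nu)<3$, and the second half follows again.

By B2, either one of $\kappa_\pm$ is positive or both are negative. In the first case we get one crossing for $E<0$. In the second we get both crossings for $E>0$.

\medskip
\emph{Case 3: $\Lambda$ is tangent to $\Fix R$.} Now $\zeta=O(|\xi|^3)$ on both $\Fix R$ and $R(\Lambda)$, and $\nu<3/2$. By \eqref{eq:Z}, on $Z^\pm$ we have $|\xi|^3=O(\eps^{6-3\nu})=o(|\zeta|)$. Thus $Z^+$ and $Z^-$ miss $R(\Lambda)$ and lie on opposite sides of $\Fix R$. The halves $Y^+$ and $Y^-$ also lie on opposite sides of $\Fix R$, and they are interchanged when $E$ changes sign. So for one sign of $E$, condition \eqref{eq:good} holds for both arcs.
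\end{proof}

\section{A symmetric homoclinic orbit of the top}\label{sec:shoot}

We return to the system \eqref{eq:ham}. Let $S$ be the reflection $y\mapsto-y$. Then $\sigma^\pm$ are the loops on the meridian, and $\Fix R=\{y=M_y=0\}$.

\subsection{Shooting across a hemisphere}

The local unstable manifold of $O$ is a graph over the $(x,y)$-plane, and its curve $y=0$ is invariant. So the orbits of $W^u(O)$ that start into the hemisphere $y>0$ form an open interval, whose ends are $\sigma^+$ and $\sigma^-$.

\begin{prop}\label{prop:shoot}
Each of these orbits returns to $y=0$, and the first return points form a regular analytic arc $\Lambda\subset\Pi$. The ends of $\Lambda$ converge to points $A^\pm\in\sigma^\pm$, at which
\[
\pm M_y<0,\qquad \pm\, bx>0 .
\]
The point $A^\pm$ is the first zero of the solution of the variational equation for $y$ along $\sigma^\pm$ that decays as $t\to-\infty$. The function $M_y$ changes sign along $\Lambda$, and $\Lambda$ crosses $R(\Lambda)$ wherever it does so.
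\end{prop}

\begin{proof}
While $y>0$, the function $m$ is positive and increasing, by \eqref{eq:cart}. Also $0<\varphi<\pi$ and $\dot\varphi\ge(1+b)m$. So the orbit returns to $y=0$ in finite time. At the return $\dot y\ne0$, because the orbit is not in $\cC$. Hence $\Lambda$ is a regular analytic arc.

Consider the normal variational equation along $\sigma^\pm$. Its unknowns are $y,M_x,M_z$. They satisfy the equations \eqref{eq:cart} for $m,M_z,y$ and the constraint
\begin{equation}\label{eq:constr}
xM_x+yM_y+zM_z=0,
\end{equation}
with $x,z,M_y$ taken from the loop. Take the solution that decays at $-\infty$ and has $y>0$ there. Up to the first zero of $y$ we have $m>0$.

The loop passes through both points $\gamma=n$ and $\gamma=-n$. There \eqref{eq:constr} reads $m=-yM_y$ and $m=yM_y$, respectively. Since $M_y=-\dot\psi$ has constant sign, $y$ cannot stay positive. Let $A^\pm$ be its first zero. This zero is simple, so the first return points of nearby orbits of $W^u(O)$ converge to it.

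At $A^\pm$ the constraint gives $(M_x,M_z)=k(z,-x)$ for some $k$. Then
\[
\dot y=k\bigl(1+b(n_1z-n_3x)^2\bigr),
\]
so $k<0$, and $x$ has the sign of $M_z$. Since $\dot M_z=bn_1m\dot\psi$, this is the sign of $\pm b$.

The map $R$ preserves $x$ and reverses $M_y$. So neither of the points $A^\pm$ equals $R(A^+)$ or $R(A^-)$, and neither lies in the closure of $R(\Lambda)$. Lemma~\ref{lem:rev} therefore applies to every sufficiently long compact subarc of $\Lambda$.
\end{proof}

\subsection{Behavior of the strong unstable orbit}

For $b>0$ the $y$-direction is the strong one, and exactly one point of $\Lambda$ lies on the strong unstable manifold of $O$.

\begin{prop}\label{prop:trap}
If $b>0$ and $n_3>0$, then $M_y<0$ at this point.
\end{prop}

\begin{proof}
In spherical coordinates,
\begin{gather}
M_y=\dot\theta\cos\varphi-m\cot\theta\sin\varphi,\qquad
M_f=-\dot\theta\sin\varphi-m\cot\theta\cos\varphi,\label{eq:My}\\
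\ddot\theta=\sin(\theta-\chi)+\cos\theta\Bigl(n_1(1-\cos\varphi)+\frac{m^2}{\sin^3\theta}\Bigr).\label{eq:theta}
\end{gather}
Let $t_*$ be the return time of the strong orbit. We claim that
\begin{equation}\label{eq:trap}
x>0,\qquad M_y<0,\qquad \dot\theta>0\qquad\text{for } t<t_* .
\end{equation}

The orbit is an analytic function of $e^{\lambda t}$ near $0$. By the symmetry $S$, the functions $x$, $M_y$ and $\theta$ are even in this variable. Normalize $y\sim e^{\lambda t}$. Then $m\sim n_1e^{\lambda t}/\lambda$, $M_z=O(e^{3\lambda t})$ and $M_f\sim-n_3e^{\lambda t}/\lambda$. Let $X,Y,\Theta$ be the coefficients of $e^{2\lambda t}$ in $x,-M_y,\theta$. From \eqref{eq:cart} and \eqref{eq:theta},
\[
2\lambda X=Y+\frac{bn_1n_3}{\lambda},\qquad
2\lambda Y=X+\frac{bn_1n_3}{\lambda^2},\qquad (4\lambda^2-1)\Theta>0 .
\]
All three coefficients are positive, so \eqref{eq:trap} holds near $-\infty$.

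Suppose that it first fails at a time $t_1<t_*$. At that time $y>0$, $m>0$ and $\theta>\chi$. Also $M_z>0$, by \eqref{eq:cart}. Each of the following possibilities contradicts the choice of $t_1$.
\begin{itemize}
\item If $x=0$, then \eqref{eq:constr} and \eqref{eq:cart} give $\dot x=M_z/y+bn_3my>0$.
\item If $\dot\theta=0$, then $M_y\le0$ and \eqref{eq:My} give $\cos\theta\ge0$. So $\ddot\theta>0$ by \eqref{eq:theta}.
\item If $M_y=0$, $x>0$ and $\dot\theta>0$, then \eqref{eq:My} gives $\dot\theta=-M_f\sin\varphi$. So $M_f<0$ and $\dot M_y=-x+bmM_f<0$.
\end{itemize}
This proves \eqref{eq:trap}.

At $t_*$ we have $m>0$, so $\gamma\ne\pm n$ and $\varphi=\pi$. Thus $M_y=-\dot\theta$ and $M_f=m\cot\theta$. Suppose that $M_y=0$. If $\cos\theta\ge0$, then $\ddot\theta>0$. If $\cos\theta<0$, then $\dot M_y<0$. Both contradict \eqref{eq:trap}.
\end{proof}

\section{Variational equations along the pendulum loops}\label{sec:var}

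\subsection{The meridian}

Along the meridian use the signed angle $\theta=\chi-\psi$, so that $y=\varphi\sin\theta$ to first order. On the loops $\dot\psi^2=2-2\cos\psi$. With $q=m/\dot\psi$, the variational equation of \eqref{eq:ham} becomes
\begin{equation}\label{eq:nve}
\frac{d\varphi}{d\psi}=\Bigl(b+\frac1{\sin^2\theta}\Bigr)q,\qquad
\frac{dq}{d\psi}=\frac{n_1\sin\theta}{2-2\cos\psi}\,\varphi-\frac12\cot\frac\psi2\;q .
\end{equation}
The coefficients are $2\pi$-periodic and holomorphic off the real axis. The zeros of $\sin\theta$ are singularities of the coordinates only, and $y$ is analytic there. The points of $2\pi\Z$ are regular singular points with exponents $\pm\lambda$. For either sign of $b$, let $D_0\sim\psi^\lambda$ and $D_1\sim(2\pi-\psi)^\lambda$ be the solutions $y$ that vanish at the ends of $(0,2\pi)$.

As $\im\psi\to+\infty$, the matrix of \eqref{eq:nve} is holomorphic in $e^{i\psi}$ and tends to
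\[
\begin{pmatrix}0&b\\ in_1e^{i\chi}/2&i/2\end{pmatrix}.
\]
The eigenvalues of this matrix are
\begin{equation}\label{eq:Delta}
\frac i2\Bigl(\frac12\pm\Delta\Bigr),\qquad \Delta^2=\frac14+2bn_1(n_1-in_3).
\end{equation}
Hence the operator $y(\psi)\mapsto y(\psi+2\pi)$ on solutions in the upper half-plane has trace $2i\cos\pi\Delta$.

\begin{lem}\label{lem:oblate}
If $-1/2\le b<0$, then $\alpha<0$ and $\beta_++\beta_-<0$.
\end{lem}

\begin{proof}
Here $\lambda=1/\nu\in[1/\sqrt2,1)$. By Proposition~\ref{prop:shoot}, the first zero of $D_0$ lies in $(\pi,2\pi)$, and the last zero of $D_1$ lies in $(0,\pi)$. At the latter point $D_0>0$ and $D_1'>0$. So $D_0D_1'-D_0'D_1>0$, and $\alpha<0$.

Continuation above the point $2\pi$ gives
\[
D_1(\psi+2\pi)=e^{-i\pi\lambda}D_0(\psi),\qquad G_1(\psi+2\pi)=e^{i\pi\lambda}G_0(\psi).
\]
By \eqref{eq:conn}, $G_0=\alpha^{-1}(1-\beta_+\beta_-)D_1-\beta_-G_1$. Computing the trace in the basis $D_0,G_0$, we get
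\[
\beta_+e^{-i\pi\lambda}-\beta_-e^{i\pi\lambda}=2i\cos\pi\Delta .
\]
The imaginary part of this identity is
\[
(\beta_++\beta_-)\sin\pi\lambda=-2\cos(\pi\re\Delta)\cosh(\pi\im\Delta).
\]
It remains to show that $|\re\Delta|<1/2$. Otherwise $\re(\Delta^2)\ge\frac14-(\im(\Delta^2))^2$. By \eqref{eq:Delta} this means $2|b|n_3^2\ge1$, which is impossible since $|b|\le1/2$ and $n_3<1$.
\end{proof}

\begin{lem}\label{lem:transv}
If $n_3=0$ and $0<b<3$, then $W^u(O)$ and $W^s(O)$ intersect transversally in $\{H=0\}$ along the loops on the meridian.
\end{lem}

\begin{proof}
Otherwise $D_0$ is proportional to $D_1$, and $D_0=\pm D_1$ by the symmetry $\psi\mapsto2\pi-\psi$. Then $g=D_0/\sin^\lambda(\psi/2)$ extends to an entire function with $g(\psi+2\pi)=\pm g(\psi)$. It is real on the real axis and grows at most exponentially. So it is a real trigonometric polynomial in $\psi/2$, of some degree $N\ge0$.

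As $\im\psi\to+\infty$, the function $\varphi=D_0/\sin\theta$ is therefore asymptotic to a nonzero multiple of $e^{i(2-\lambda-N)\psi/2}$. By \eqref{eq:Delta},
\[
2-\lambda-N=\tfrac12\pm\Delta,\qquad \Delta=\sqrt{2\lambda^2-7/4},\qquad 1<\lambda<2 .
\]
The plus sign is impossible, because $\Delta>1/2$. The minus sign gives $\Delta-\lambda=N-3/2$. But $|\Delta-\lambda|<1/2$ for $1<\lambda<2$.
\end{proof}

\subsection{The equator}

Let $n_3=0$ and $b>0$, and put $a=1+b=\lambda^2$. On the equatorial loops $am^2=2(1-\cos\varphi)$ and $1-\cos\varphi=2/\cosh^2\tau$, where $\tau=\sqrt a\,t$. Linearizing \eqref{eq:theta} in $x=\cos\theta$ gives $\ddot x=(\cos\varphi-m^2)x$. This is the P\"oschl--Teller equation
\begin{equation}\label{eq:PT}
\frac{d^2x}{d\tau^2}=\Bigl(k^2-\frac{\ell(\ell+1)}{\cosh^2\tau}\Bigr)x,\qquad
k=\frac1{\sqrt a},\quad \ell=\frac2a .
\end{equation}
Its solution that decays at $-\infty$ is
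\[
x_0(\tau)=e^{k\tau}\,{}_2F_1\Bigl(-\ell,\ell+1;1+k;\frac{1+\tanh\tau}2\Bigr).
\]

\begin{lem}\label{lem:equator}
\begin{enumerate}
\item If $0<b<3$ and $b\ne1$, then the coefficients \eqref{eq:conn} for the equator satisfy $\alpha\ne0$ and $\beta_+=\beta_-\ne0$.
\item If $b>3$, then $x_0'(0)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
1. The equation is even in $\tau$, so $\beta_+=\beta_-$. Near the ends of the loop, $e^{-|\tau|}$ is an analytic coordinate on the equator. The connection formula of Gauss therefore gives, up to positive factors,
\[
\alpha=\frac{\Gamma(1+k)\Gamma(k)}{\Gamma(k-\ell)\Gamma(k+\ell+1)},\qquad
\beta_\pm=\frac{\sin\pi\ell}{\sin\pi k}.
\]
For $1<a<4$ we have $k-\ell\in(-1,0)$, so $\alpha\ne0$. Also $\ell\in(1/2,2)$, so $\beta_\pm=0$ only for $\ell=1$, that is, for $b=1$.

2. Now $0<\ell<k$. The function $w=(\cosh\tau)^{-k}$ solves \eqref{eq:PT} with $\ell$ replaced by $k$. So $x_0'w-x_0w'$ vanishes at $-\infty$ and increases while $x_0>0$. It follows that $x_0/w$ has positive derivative everywhere. Since $w'(0)=0$, we get $x_0'(0)>0$.
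\end{proof}

\section{Proof of Theorem \ref{thm:main} for two equal moments}\label{sec:proof}

Assumption A1 holds because $\lambda\ne1$. There are four cases.

\medskip
\emph{Case $b>0$, $n_3>0$.} Take a point where $M_y$ changes sign along the arc $\Lambda$ of Proposition~\ref{prop:shoot}. Its orbit $\delta$ is an $R$-symmetric homoclinic orbit along which $W^u(O)$ and $W^s(O)$ cross. By Proposition~\ref{prop:trap} it is not the strong unstable orbit. So it is tangent to the weak direction at $-\infty$, and by symmetry at $+\infty$.

The weak direction is the $x$-direction, which is fixed by $S$. Hence $S(\delta)$ leaves and enters $O$ along the same rays as $\delta$. It differs from $\delta$, because it starts into $y<0$. Theorem~\ref{thm:weak} applies.

\medskip
\emph{Case $b>3$, $n_3=0$.} The strong unstable orbit is now the equatorial loop. Consider the part of $\Lambda$ formed by the orbits that start with $x>0$. Near its end $A^+$ we have $M_y<0$. Near its other end the orbits follow the equator. They return with $z$ close to $-1$, and with $\dot x>0$ by Lemma~\ref{lem:equator}. Since $\dot x=-zM_y$ on $\Pi$, we have $M_y>0$ there. So $M_y$ changes sign away from the strong orbit, and we conclude as in the first case.

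\medskip
\emph{Case $-1/2\le b<0$.} We apply Theorem~\ref{thm:strong} to the meridian. Assumption B1 holds with $\nu=1/\lambda\le\sqrt2<3/2$. Assumption B2 follows from Lemma~\ref{lem:oblate}, and B3 from Proposition~\ref{prop:shoot}.

\medskip
\emph{Case $0<b<3$, $b\ne1$, $n_3=0$.} We apply Theorem~\ref{thm:strong} to the equator and the reflection $x\mapsto-x$. Assumption B1 holds with $\nu=\sqrt{1+b}<2$, and B2 follows from Lemma~\ref{lem:equator}.

A loop on the meridian meets the equator orthogonally at $\gamma=-r$. So it passes through the fixed curve of the corresponding reversor $R'$. By Lemma~\ref{lem:transv}, the trace of $W^u(O)$ at that point is transverse to its $R'$-image. It is therefore also transverse to $\Fix R'$. This is B3. \qed

\appendix

\section{Three distinct moments of inertia}\label{app:euler}

We complete the proof of Theorem~\ref{thm:main}. The splitting computed below is that of Kozlov and Ziglin \cite{Ko,Z1}; see also \cite{Do}. We include it to have the statement about entropy at $c=0$ for every $r\ne0$.

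Let $a_1>a_2>a_3$ be the eigenvalues of $I^{-1}$, and let $e_2$ be the middle axis. After rescaling, a high energy level becomes the level $h=a_2/2$ of the system with $r$ replaced by $\eps r$, where $\eps$ is small. There are unit vectors $e_+,e_-\perp e_2$, not parallel, such that
\[
F=\langle M,e_+\rangle\langle M,e_-\rangle
\]
is proportional to $\langle M,I^{-1}M\rangle-a_2|M|^2$. For $\eps=0$ this is an integral. The orbits $M=\pm e_2$ are hyperbolic and periodic, and $dF=0$ on them. Each plane $e_\pm^\perp$ contains two connections between these orbits. They run in one direction in $e_+^\perp$ and in the other direction in $e_-^\perp$.

Let $e$ be one of $e_\pm$. In $e^\perp$ the vector $I^{-1}M-a_2M$ is parallel to $e$. On a connection in this plane,
\[
M=\frac{g}{\cosh\kappa t}+e_2\tanh\kappa t,\qquad
\gamma=\cos\vartheta\;e+\sin\vartheta\;M\times e,\qquad \vartheta=\vartheta_0-a_2t,
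\]
where $\kappa\ne0$ and $g$ is a unit vector orthogonal to $e$ and $e_2$. We have $\langle e,\gamma\times r\rangle=\sin\vartheta\,\langle r,M\rangle$. So the Melnikov function for $F$ is a nonzero multiple of
\[
\int_{\R}\sin(\vartheta_0-a_2t)\,
\frac{\langle r,g\rangle+\langle r,e_2\rangle\sinh\kappa t}{\cosh^2\kappa t}\,dt .
\]
At a nonzero frequency, the Fourier transform of $\cosh^{-2}$ is real and nonzero, and that of $\sinh/\cosh^2$ is imaginary and nonzero. So this function is a nonzero sinusoid in $\vartheta_0$ unless $r\parallel e$. If $r$ is parallel to neither of $e_\pm$, we obtain a cycle of transverse heteroclinic orbits for all small $\eps>0$.

There remains the Hess case $r\parallel e$. Then the torus $\langle M,e\rangle=0$ in the energy level stays invariant. It consists of two hyperbolic periodic orbits $P,P'$ and of connections from $P$ to $P'$. By the computation in the other plane, both branches of $W^u(P')$ meet $W^s(P)$ transversally.

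The angle $\vartheta$ extends to a neighborhood $\{|\langle M,e\rangle|\le d\}$ of the torus, and $\dot\vartheta$ is close to $-a_2$ there. The manifold $W^u(P')$ leaves this neighborhood through two circles, each a graph over $\vartheta$. On each circle choose a short arc around a transverse heteroclinic point. Let $Q$ be the union of two thin rectangles around these arcs, and call a path traversing if it runs along one of the rectangles.

The flow takes a traversing path to a path that begins at a definite distance from $W^s_{loc}(P)$ and meets it. Follow the part before the first meeting point through the neighborhood. Along this part, the change of $\vartheta$ during the passage starts from a uniformly bounded value and tends to infinity. When the change is large, the exit point is uniformly close to one of the two circles. So the exit path traverses $Q$ once for every sufficiently large number of turns. Two fixed large numbers of turns define sets $Q_1,Q_2$ to which Lemma~\ref{lem:paths} applies. \qed

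\section{The Goryachev--Chaplygin top with nonzero area constant}\label{app:GC}

We prove Theorem~\ref{thm:GC}. Let $n_3=0$ and $b=3$, so that $m=M_x$. Equations \eqref{eq:cart} hold for every $c$, and they give
\begin{equation}\label{eq:F}
\dot F=c\,M_y,\qquad F=m(M_y^2+M_z^2)-xM_z .
\end{equation}

For $c=0$ we use the classical separation of variables, in the following form. For $(\zeta_1,\zeta_2)\in\C^2\setminus\{0\}$ write $\zeta_j=p_j+iq_j$ and $w_j=|\zeta_j|^2$, and set
\[
m=\frac{w_1-w_2}2,\quad M_y+iM_z=\zeta_1\bar\zeta_2,\quad
x=\frac{2\im(\zeta_1\zeta_2)}{w_1+w_2},\quad z-iy=\frac{\zeta_1^2+\bar\zeta_2^2}{w_1+w_2}.
\]
This is a double cover of $\{c=0,\ M\neq0\}$, with deck transformation $\zeta\mapsto-\zeta$. Put
\[
K(\zeta)=\tfrac12w^3-(h-1)w-2q^2 .
\]
The energy level is $K(\zeta_1)+K(\zeta_2)=0$, and on it $F=K(\zeta_1)$. In the time given by $dt=(w_1+w_2)\,d\tau$, each $\zeta_j$ satisfies $d\zeta/d\tau=-i\,\partial K/\partial\bar\zeta$. In particular,
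\begin{equation}\label{eq:pq}
\frac{dp}{d\tau}=\bigl(\tfrac32w^2-h-1\bigr)q,\qquad \frac{dw}{d\tau}=-4pq .
\end{equation}

Write $h-1=\frac32w_0^2$ with $w_0>0$ small. The points $\pm\sqrt{w_0}$ are saddles of $K$, with value $-w_0^3$. Let $\zeta_1(\tau)$ be the connection between them on which $q_1>0$ and $w_1>w_0$. Let $\zeta_2(\tau)$ be the periodic orbit $K=w_0^3$, of period $T$. Then $\zeta_2(\tau+T/2)=-\zeta_2(\tau)$, and
\begin{equation}\label{eq:levels}
4q_1^2=(w_1-w_0)^2(w_1+2w_0),\qquad 4q_2^2=(w_2+w_0)^2(w_2-2w_0).
\end{equation}
Normalize both solutions to lie on the positive imaginary axis at $\tau=0$.

The orbits $(\zeta_1(\tau),\zeta_2(\tau+s))$ are homoclinic to the hyperbolic periodic orbit $(\sqrt{w_0},\zeta_2)$. They fill a surface along which the restriction of $dF$ to the energy level does not vanish. By \eqref{eq:F}, for small $c$ the values of $F$ on the perturbed unstable and stable manifolds differ by $c\,\mathcal M(s)+o(c)$, where
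\[
\mathcal M(s)=\lim_{N\to\infty}\int_{-NT}^{NT+T/2}(w_1+w_2)(p_1p_2+q_1q_2)\,d\tau
\]
and $\zeta_2$ is evaluated at $\tau+s$. The limits of integration are chosen so that both endpoints tend to the same point of the periodic orbit. Clearly $\mathcal M(s+T/2)=-\mathcal M(s)$. So if $\mathcal M(0)\ne0$, the two analytic manifolds cross for small $c\ne0$, and the entropy is positive.

We show that $\mathcal M(0)\to2\pi$ as $w_0\to0$. On bounded intervals of $\tau$, both $\zeta_1$ and $\zeta_2$ converge to the same loop through the origin. This limit is the pendulum loop $\sigma^-$, along which $\int M_y\,dt=2\pi$. It remains to estimate the two tails on which $|\zeta_1|\le\rho$, for small $\rho$.

On each tail $p_1$ is monotone and $\int|q_1|\,d\tau\le\rho$, by \eqref{eq:pq}. By \eqref{eq:levels}, $w_1|p_1|=w_0^{3/2}+O(|q_1|)$. So the integrand equals
\[
\pm w_0^{3/2}p_2+p_1\cdot w_2p_2+O(|q_1|).
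\]
Since $|p_2|\,d\tau=|dw_2|/(4|q_2|)$, formula \eqref{eq:levels} gives
\[
\int_0^T|p_2|\,d\tau=O(w_0^{-1/2}),\qquad \int_0^Tw_2|p_2|\,d\tau=O(1).
\]
The functions $p_2$ and $w_2p_2$ have mean zero, so their integrals over any interval obey the same bounds. Integrating the second term by parts, we find that the tails contribute $O(w_0+\rho)$. Let $w_0\to0$ and then $\rho\to0$. \qed

\end{document}
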